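\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tP}{\widetilde{\mathcal{P}}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\git}{/\!\!/}
\newcommand{\IO}{I\underline{\Omega}}
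\newcommand{\Ovir}{\widehat{\mathcal{O}}^{\mathrm{vir}}}
\newcommand{\lr}{\longrightarrow}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\DTK}{DTK}

\title[Kirwan Blowups and Intersection Cohomology]{A Dolbeault Theorem for Intersection Cohomology and Virtual Structure Sheaves of Kirwan Blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kiem and Savvas defined $K$-theoretic generalized Donaldson-Thomas invariants using the virtual structure sheaf of a Kirwan partial desingularization. We show that the obstruction bundle in their construction computes intersection cohomology. For every smooth Artin stack with stable points and a quasi-projective good moduli space $X$, the Hodge pieces of the intersection complex of $X$ are the derived pushforwards of the exterior powers of this bundle, twisted by one explicit line bundle. In particular, when $X$ is projective, each $IH^{p,q}(X)$ is a cohomology group of a vector bundle.

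We deduce that, for a critical locus in such a stack, the symmetrized $K$-theoretic invariants of the Kirwan blowup are the refined BPS invariants. As applications, we obtain integrality and wall crossing formulas for quivers with potential, with no restriction on stabilizers, and we compute the invariants of $\bC^3$ in all degrees.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A moduli stack with strictly semistable objects has stabilizers of positive dimension, and the usual constructions of virtual cycles do not apply to it. There are two rather different ways of extracting invariants from such a stack.

The first is to blow it up. Building on Kirwan's partial desingularization \cite{Kir85}, Kiem-Li-Savvas \cite{KLS} and Savvas \cite{Sav} attach to a moduli stack $\mM$ of semistable objects on a Calabi-Yau threefold a Deligne-Mumford stack $\tM$ with a virtual cycle (see \cite{HRS} for a derived version). Kiem and Savvas equipped $\tM$ with an almost perfect obstruction theory and a virtual structure sheaf \cite{KS1}. They then proved localization formulas for such sheaves and a formula for simple $\bC^*$-wall crossings \cite{KS2}.

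The second is to use Hall algebras and Hodge theory. This leads to the invariants of Joyce-Song \cite{JS} and to refined BPS invariants. For a quiver with potential, the latter come from the vanishing cycles of the intersection complex of a good moduli space, by Meinhardt-Reineke \cite{MR} and Davison-Meinhardt \cite{DM}.

The problem of comparing the two approaches was raised in \cite[\S1.1]{KLS}. In the absence of stabilizers, the work of Nekrasov-Okounkov \cite{NO} and Thomas \cite{Tho} relates $K$-theoretic invariants to Hodge theory. In their presence, the comparison is a problem even for a smooth stack, where it asks for a coherent description of intersection cohomology on the Kirwan blowup. Kirwan \cite{Kir86} obtains intersection Betti numbers from the blowup by subtracting a correction at each step. Other descriptions use the cohomology of the stack, often under a balancing or symmetry hypothesis (cf.\ \cite{Kiem, MR, Kin, BDIKP}).

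In this paper we show that no corrections are needed once the cotangent bundle of the blowup is replaced by the obstruction bundle of \cite{KLS}.

\medskip

Let $\xX$ be a smooth Artin stack of dimension $n$ with stable points and a quasi-projective good moduli space $X$. Let $\rho\colon\tX\to X$ be its Kirwan partial desingularization, with exceptional divisor $D=\sum D_i$, and let $c_i$ be the codimension of $\rho(D_i)$ in $X$. We put
$$E=\big(\rho^*\Omega_X+\Omega_{\tX}(\log D)(-2D)\big)^{\vee\vee},\qquad L=\oO_{\tX}\Big(\sum c_iD_i\Big),$$
where the sum of sheaves is taken inside $\Omega_{\tX}$. Then $E$ is a vector bundle of rank $n$. Our main result (Theorem~\ref{main}) is a canonical isomorphism
\begin{equation}\label{intro1}
R\rho_*\big(\wedge^pE\otimes L\big)\cong\gr^F_{-p}\DR(\IC_X)[p-n]
\end{equation}
for every $p$, compatible with multiplication by differential forms. No symmetry hypothesis is imposed. For projective $X$ we obtain the Dolbeault theorem (Corollary~\ref{dolb})
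$$IH^{p,q}(X)\cong H^q\big(\tX,\wedge^pE\otimes L\big).$$
It applies to every GIT quotient of a smooth projective variety with stable points, and to moduli of bundles of any rank and degree on a curve of genus at least two.

Now let $\mM\subset\xX$ be the critical locus of a function $f$, with good moduli space $M$. Then $\tM$ is the zero locus of $df\in\Gamma(E)$. The twist by $L$ turns out to be the Nekrasov-Okounkov twist by a square root of the virtual canonical bundle, rounded to a line bundle. Hence \eqref{intro1} computes the pushforward of the symmetrized virtual structure sheaf $\Ovir_{\tM}$ (Theorem~\ref{kos}). If a torus scales $f$ by a nontrivial character $\kappa$, we express this pushforward through the vanishing cycles $\varphi_f\IC_X$. For proper $M$, the result (Theorem~\ref{bps}) holds in each cohomological degree:
$$\bH^i\big(\tX,\Ovir_{\tM}\big)\cong\bigoplus_{\lambda\in\bQ}H^i(M,\varphi_f\IC_X)_\lambda\otimes\kappa^{n/2-\lambda}.$$
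Here $\lambda$ is the grading that defines the Hodge spectrum.

For quivers with potential, it follows that the invariants of Kiem-Savvas are the exponents in the product expansion of the framed partition function, and that they satisfy the Kontsevich-Soibelman wall crossing formula (Theorem~\ref{quiver}). For $\bC^3$, they equal the rational function in Nekrasov's formula in every degree (Corollary~\ref{c3}).

The results on virtual structure sheaves concern global critical loci. Besides quivers with potential, these include local curves \cite{KM} and the dual obstruction cones \cite{JT} of zero loci in smooth stacks with good moduli spaces. For a general Calabi-Yau threefold they apply \'etale locally on the good moduli space. We do not treat the gluing problem.

\medskip

The proof of \eqref{intro1} reduces to a linear quotient $V\git G$. We grade a $p$-form of scaling weight $w$ by $\delta=w-2p+n$. The left hand side is obtained from its restriction to the punctured cone by discarding negative $\delta$. The key estimate (Theorem~\ref{estimate}) says that the right hand side lives in $\delta>0$. By duality its local cohomology lives in $\delta<0$, so it is obtained by the same truncation.

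Several ingredients come from elsewhere. The estimate uses the Hodge cohomology of quotient stacks, as in \cite{Tel}, and Weber's argument for lifting maps to intersection complexes \cite{Web}. Twisted logarithmic forms of a similar shape occur in the work of Pardon-Stern on $L^2$-cohomology \cite{PS}. The passage from Koszul complexes to vanishing cycles uses Saito's $V$-filtration, in the spirit of Sabbah's proof of the Barannikov-Kontsevich theorem \cite{Sab}.

\subsection*{Layout of the paper}
In \S\ref{S2} we construct the bundle $E$, and in \S\ref{S3} we recall what we need about Hodge modules. The weight estimate is proved in \S\ref{S4} and the Dolbeault theorem in \S\ref{S5}. Virtual structure sheaves are the subject of \S\ref{S6}, and \S\ref{S7} contains the applications to quivers.

\subsection*{Notation and conventions}
We work over $\bC$, with stacks of finite type and with affine diagonal. We write $\tT_A$ for the tangent sheaf of a smooth variety $A$. Mixed Hodge modules are right $\mathcal D$-modules with increasing Hodge filtration $F$. The symbols $\bQ_Y$ and $\IC_Y$ denote the constant and the intersection Hodge module, so that $\IC_Y=\bQ_Y[\dim Y]$ for smooth $Y$. A form or cohomology class has \emph{weight} $w$ for a $\bC^*$-action if pullback by $s\in\bC^*$ multiplies it by $s^w$. The word weight is never used in the sense of mixed Hodge theory.

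\section{Kirwan Blowups and the Obstruction Bundle}\label{S2}

In this section we define the sheaves of forms that appear in the main theorem and describe them on linear quotients.

\subsection{Partial desingularization}\label{S2.1}
Throughout, $\xX$ is a smooth irreducible Artin stack with a good moduli space $\pi\colon\xX\to X$, where $X$ is quasi-projective. A point of $\xX$ is \emph{stable} if it is closed and has finite stabilizer. We assume that stable points exist. They form a dense open substack $\xX^s=\pi^{-1}(X^s)$. We put $n=\dim X$.

If $\xX\neq\xX^s$, the points with stabilizer of maximal dimension form a smooth closed substack $\mathcal Z$. The Kirwan blowup is the blowup along $\mathcal Z$, with the strict transform of $\pi^{-1}\pi(\mathcal Z)$ removed. By \cite{Kir85, ER}, iterating this operation produces a smooth Deligne-Mumford stack $\tX$ whose coarse space $\widetilde X$ is projective over $X$. We write $\rho$ for both maps $\tX\to X$ and $\widetilde X\to X$. The complement of $\xX^s$ in $\tX$ is a divisor. Let $D=\sum D_i$ be this reduced divisor, decomposed into irreducible components.

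The centers and their saturations, and hence $(\tX,D)$, are compatible with the following operations:
\begin{enumerate}
\item[(a)] base change along an \'etale morphism $X'\to X$;
\item[(b)] product with a smooth variety;
\item[(c)] passage from $[U/H]$ to $[U/H']$, for $H'\subset H$ of finite index.
\end{enumerate}

By the slice theorem \cite[Theorems 1.2 and 4.12]{AHR}, \'etale locally on $X$ the stack $\xX$ is of the form $[V/H]$. Here $H$ is the reductive stabilizer of a closed point and $V$ is a representation. Writing $V=V_0\oplus N$ with $V_0=V^{H^\circ}$, we have $[V/H^\circ]=V_0\times[N/H^\circ]$. This singles out the following case.

\begin{defi}\emph{(Cone model)}
A \emph{cone model} is a stack $[V/G]$ with stable points, where $G\neq1$ is connected reductive and $V$ is a representation with $V^G=0$. We let $\bC^*$ act on it by scaling $V$.
\end{defi}

\begin{lem}\label{cone}
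Let $\xX=[V/G]$ be a cone model and $\mathcal P=[\bP(V)^{ss}/G]$. Then $\tX$ is the total space of the pullback of $\oO(-1)$ to $\tP$, with $\bC^*$ scaling the fibers. The divisor $D$ is the union of the zero section $D_1=\rho^{-1}(0)_{\mathrm{red}}$ and the preimage of the exceptional divisor of $\tP$.
\end{lem}

\begin{proof}
The first Kirwan blowup is the total space of $\oO(-1)$ over $\mathcal P$. Let $h$ be a homogeneous invariant of degree $e>0$. The part lying over $\{h\neq0\}$ is the saturated open substack
$$\big[(\{h=1\}\times\mathbb A^1)/(G\times\mu_e)\big],$$
where $G$ acts trivially on $\mathbb A^1$. By (a), (b) and (c), the remaining blowups are pulled back from $\mathcal P$. Finally, $h$ vanishes on this substack exactly along the zero section.
\end{proof}

By induction on the maximal dimension of a stabilizer, it follows that $D$ has normal crossings for every $\xX$.

\subsection{The obstruction bundle}
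Let $c_i=\operatorname{codim}_X\rho(D_i)$ and $\Delta=\sum c_iD_i$.

\begin{defi}\emph{(Obstruction bundle and twisted forms)}\label{defE}
Let $E\subset\Omega_{\tX}$ be the reflexive hull of the sum of $\Omega_{\tX}(\log D)(-2D)$ and the image of $\rho^*\Omega_X$. Put $L_+=\oO(\Delta)$ and $L_-=\oO(\Delta-D)$. We define subsheaves of $\Omega^p_{\tX}(*D)$ by
$$\aA^p_\pm=\wedge^pE\otimes L_\pm,\qquad \bB^p=\aA^p_-\cap\Omega^p_{\tX}(\log D).$$
\end{defi}

The next lemma shows that $E$ is locally free. The name is explained by Proposition~\ref{kls}.

\begin{lem}\label{bundle}
\begin{enumerate}
\item Near a general point of $\rho(D_i)$, the slice has the form $V_0\times\mathcal N$ with $\mathcal N=[N/H]$ and $N^{H^\circ}=0$. We have $\dim\mathcal N=c_i$, and $D_i$ corresponds to the first exceptional divisor $D_1$ of $\mathcal N$. At its generic point,
\begin{equation}\label{generic}
E=\Omega_{V_0}\boxplus\Omega_{\widetilde{\mathcal N}}(\log D_1)(-2D_1).
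\end{equation}
\item The sheaves $E$ and $L_\pm$ pull back under (a) and (c). Under product with a smooth variety $B$, they become $E\boxplus\Omega_B$ and $L_\pm\boxtimes\oO_B$.
\item The sheaf $E$ is locally free of rank $n$, and $\det E=K_{\tX}(D-2\Delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take the slice $[(V_0\oplus N)/H]$ at a point $x\in\rho(D_i)$, with $V_0=V^{H^\circ}$. By Lemma~\ref{cone}, the first exceptional divisor has image $V_0/H$, and the image of any other component of $D$ strictly contains $V_0/H$. Suppose that $x$ is general. Then the dimension and the number of components of the stabilizer of the closed point are constant along $\rho(D_i)$ near $x$. The first property forces $D_i$ to correspond to the first exceptional divisor. The second forces $H$ to act trivially on $V_0$.

Now $\Omega_X$ is generated by $\Omega_{V_0}$ and the differentials of homogeneous invariants on $N$. These invariants have degree at least two, so their differentials lie in $\Omega_{\widetilde{\mathcal N}}(\log D_1)(-2D_1)$. This gives \eqref{generic}.

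(2) Only the assertion about $E$ under (c) is not immediate. As $E$ is reflexive, we may check it at the generic points of $D$. There the cover is modeled on $V_0\times[N/H']\to V_0\times[N/H]$ with $H'$ of finite index, and \eqref{generic} is preserved.

(3) By (2) and induction, we may assume that $\xX$ is a cone model and that $E$ is locally free off $D_1$. Since $E$ is $\bC^*$-equivariant, locally on $\tP$ its restriction to $\tX-D_1$ has a frame of sections of weight two. By reflexivity and \eqref{generic}, a homogeneous section extends across $D_1$ if and only if its weight is at least two. So this frame is a frame of $E$. The determinant is read off from \eqref{generic}.
\end{proof}

Thus $\bB^\bullet\subset\aA_-^\bullet\subset\aA_+^\bullet$ are reflexive sheaves, stable under wedge product with forms pulled back from $X$.

On a cone model, we attach to a $p$-form of weight $w$, or to a cohomology class of such forms, the integer
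\begin{equation}\label{delta}
\delta=w-2p+n.
\end{equation}

\begin{lem}\label{extend}
Let $\xX$ be a cone model. Locally on $\tP$, a nonzero homogeneous section over $\tX-D_1$ of one of the following sheaves extends across $D_1$ if and only if the condition below it holds:
$$\begin{array}{c|c|c|c}
\Omega^p(\log D)&\aA_+^p&\aA^p_-&\bB^p\\ \hline
w\geq0&\delta\geq0&\delta>0&w\geq0\text{ and }\delta>0.
\end{array}$$
\end{lem}

\begin{proof}
By reflexivity, it suffices to look at the generic point of $D_1$. Let $\xi$ be a fiber coordinate, which has weight one. There $\Omega^p(\log D)$ has a frame of weight zero. Since $c_1=n$, formula \eqref{generic} gives $\aA^p_+=\xi^{2p-n}\Omega^p(\log D)$ and $\aA_-^p=\xi\aA^p_+$.
\end{proof}

\section{Hodge Modules and Modules over Differential Forms}\label{S3}

Here we recall some results of Saito \cite{Sai88, Sai90, Sai00}; see also \cite[\S4]{KeS}. We phrase them so that the main theorem becomes a local statement about sheaves.

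\subsection{Koszul duality}\label{S3.1}
Fix a closed embedding of $X$ into a smooth variety $A$. Regard $\Omega_A^\bullet$ as a graded algebra with zero differential. Let $\mathsf D(A)$ be the derived category of graded $\Omega^\bullet_A$-modules $N=\bigoplus_p N^p$ with bounded coherent cohomology. Put
$$\Phi(N)=\operatorname{Tot}\Big(\bigoplus_pN^p[n-p]\otimes\Sym\tT_A\Big),$$
where the additional differential is multiplication by the identity element of $\Omega_A\otimes\tT_A$. By Koszul duality \cite{BGG, MiR}, $\Phi$ is an equivalence onto the bounded derived category of coherent graded $\Sym\tT_A$-modules. Its inverse is given by the Koszul complex. It commutes with \'etale base change and external products, and the same holds equivariantly.

For a mixed Hodge module $\sM$ on $A$, the complex $\gr^F\DR(\sM)$ is the Koszul complex of $\gr^F\sM$. Hence the object $\bigoplus_p\gr^F_{-p}\DR(\sM)[p-n]$ of $\mathsf D(A)$ corresponds to the sheaf $\gr^F\sM$. Its formation commutes with direct images that are proper on the support (\cite[2.3.7]{Sai88}, \cite{Lau}).

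\begin{defi}\emph{(Intersection forms)}
We put $\IO^p_X=\gr^F_{-p}\DR(\IC_X)[p-n]$. Thus $\IO_X^\bullet\in\mathsf D(A)$ and $\Phi(\IO^\bullet_X)=\gr^F\IC_X$.
\end{defi}

The complex $\IO_X^p$ lies in degrees at most $n-p$. By the decomposition theorem it is a direct summand of $R\rho_*\Omega^p_{\tX}$. The polarization of $\IC_X$ gives an isomorphism
\begin{equation}\label{duality}
R\mathcal{H}om_A\big(\IO^p_X,\omega_A[\dim A]\big)\cong\IO_X^{n-p}[n],
\end{equation}
compatible with automorphisms.

\subsection{Logarithmic forms}
Let $j\colon X^s\to X$ be the inclusion and put
$$J=R\rho_*\Omega^\bullet_{\tX}(\log D)\in\mathsf D(A).$$
This is the object attached to the complex of mixed Hodge modules $j_*\bQ_{X^s}[n]$. Indeed, on a smooth chart of $\tX$, logarithmic forms compute the direct image from the complement of $D$ by \cite[3.11]{Sai90}. Taking invariants under the finite local groups gives the same statement on $\widetilde X$. These local identifications glue, as they come from isomorphisms of filtered $\mathcal D$-modules that are generically the identity. We then push forward to $X$.

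By strictness, $\hH^i\Phi(J)=\gr^F\hH^i(j_*\bQ_{X^s}[n])$. Since $X^s$ has quotient singularities, $\bQ_{X^s}[n]=\IC_{X^s}$. So $\hH^i\Phi(J)=0$ for $i<0$, and
\begin{equation}\label{sub}
\gr^F\IC_X\subset\hH^0\Phi(J).
\end{equation}
This inclusion defines a canonical morphism $\iota\colon\IO^\bullet_X\to J$. If a group acts on $\xX$ and $A$, the subsheaf \eqref{sub} is invariant, so $\IO_X^\bullet$ and $\iota$ are equivariant.

\subsection{Hodge cohomology}
For a complex $\sM$ of mixed Hodge modules on $X$, put
$$H^{p,q}(\sM)=\bH^{p+q}\big(X,\gr^F_{-p}\DR\sM\big).$$
Thus $H^{p,q}(\IC_X[-n])=\bH^q(X,\IO_X^p)$. Let $h\colon Y\to X$ be a morphism from a variety with quotient singularities. Restriction from a relative compactification of $Y$ gives a map
\begin{equation}\label{gamma}
H^{p,q}(h_*\bQ_Y)\lr H^q(Y,\Omega_Y^{[p]})
\end{equation}
to the cohomology of reflexive forms. It is compatible with pullback along morphisms over $X$, and it is an isomorphism when $h$ is proper (cf.\ \cite[Theorem 4.2]{Sai00}).

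\section{A Weight Estimate for Linear Quotients}\label{S4}

In this section $\xX=[V/G]$ is a cone model, so $X=V\git G$ is affine. We write $\tX=[\widetilde V/G]$ and fix a maximal torus $S\subset G$. The Lie algebras are $\mathfrak s\subset\mathfrak g$. Our goal is the following.

\begin{thm}\label{estimate}\emph{(Weight estimate)}
Every weight $w$ of $\bH^*(X,\IO_X^p)$ satisfies $w\geq0$ and $\delta>0$. Every weight of the local cohomology $\bH^*_{\{0\}}(X,\IO^p_X)$ satisfies $\delta<0$.
\end{thm}

\subsection{The Cartan complex}
For a smooth $G$-variety $U$, contraction with the infinitesimal action defines a complex in degrees $0,\dots,p$,
$$\mathcal C^p_U=\big[\Omega^p_U\to\Omega_U^{p-1}\otimes\mathfrak g^\vee\to\cdots\to\oO_U\otimes\Sym^p\mathfrak g^\vee\big].$$
Put $H^{p,q}_G(U)=\bH^q(U,\mathcal C^p_U)^G$. This is contravariant in the pair $(U,G)$. It does not change when we remove a closed subset of codimension at least $q+2$. If the stabilizers are finite, then $\Omega_U\to\oO_U\otimes\mathfrak g^\vee$ is surjective and $\mathcal C^p_U$ resolves the $p$-th exterior power of its kernel. In this case $H^{p,q}_G(U)=H^q([U/G],\Omega^p)$.

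\subsection{Lifting intersection classes to the stack}

\begin{lem}\label{lift}
Let $\alpha\in\bH^q(X,\IO^p_X)$ be nonzero of weight $w$. Then there is a nonzero class $\beta\in H_G^{p,q}(V)$ of weight $w$. If $p+q=n$, we may choose $\beta$ so that its restriction to $H^{p,q}_S(V^S)$ vanishes.
\end{lem}

\begin{proof}
Note that $q\leq n$. Choose a representation $W$ of $G$ and an open subset $W^\circ$ on which $G$ acts freely with quasi-projective quotient, and whose complement has codimension $m\geq n+2$. Consider the smooth varieties
$$\widetilde Y=(\widetilde V\times W^\circ)/G\lr Y=(V\times W^\circ)/G\longleftarrow Y_S=V^S\times W^\circ/S,$$
with their maps $\tilde h$, $h$ and $h_S$ to $X$. We have $H^q(Y,\Omega^p)=H_G^{p,q}(V\times W)$, and similarly for $\widetilde Y$ and $Y_S$. Composing \eqref{gamma} with restriction to $0\in W$, we get a commutative diagram
\begin{equation}\label{diagram}
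\begin{array}{ccccc}
H^{p,q}(\tilde h_*\bQ_{\widetilde Y})&\longleftarrow&H^{p,q}(h_*\bQ_Y)&\lr&H^{p,q}(h_{S*}\bQ_{Y_S})\\
\downarrow&&\downarrow&&\downarrow\\
H^{p,q}_G(\widetilde V)&\longleftarrow&H^{p,q}_G(V)&\lr&H^{p,q}_S(V^S)
\end{array}
\end{equation}
whose bottom row is $\bC^*$-equivariant.

\smallskip\noindent\emph{Step 1: construction of $\beta$.}
We argue as in \cite{Web}. As $h$ is dominant, there is a projective birational morphism $r\colon Y'\to Y$ from a smooth variety such that $hr$ factors through $\widetilde X$. The decomposition theorem for $\rho$, pullback, and the trace of $r$ give a morphism
$$a\colon\IC_X[-n]\lr\rho_*\bQ_{\widetilde X}\lr h_*r_*\bQ_{Y'}\lr h_*\bQ_Y.$$
Over a dense open subset of $X$, it is the adjunction map $\bQ_X\to h_*\bQ_Y$. Let $\beta$ be the component of weight $w$ of the image of $a(\alpha)$ in $H_G^{p,q}(V)$.

\smallskip\noindent\emph{Step 2: $\beta\neq0$.}
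Locally, $\widetilde Y\to\widetilde X$ is the quotient of a projection with fiber $W^\circ$ by a finite group. Moreover $H^k(W^\circ)=0$ for $0<k<2m-1$. So the cone of $\rho_*\bQ_{\widetilde X}\to\tilde h_*\bQ_{\widetilde Y}$ lies in ordinary degrees, hence in perverse degrees, at least $2m-1>n$. The composite of $a$ with $h_*\bQ_Y\to\tilde h_*\bQ_{\widetilde Y}$ therefore factors through a morphism
$$a'\colon\IC_X[-n]\lr\rho_*\bQ_{\widetilde X},$$
which is generically the identity. By \eqref{diagram}, the restriction of $\beta$ to $H_G^{p,q}(\widetilde V)=H^q(\tX,\Omega^p)$ is the component of weight $w$ of $a'(\alpha)$.

Put $P=H^{p,q}({}^{\mathfrak p}\tau_{\leq n}\rho_*\bQ_{\widetilde X})$. By the decomposition theorem, $P$ is a subspace of $H^q(\tX,\Omega^p)$. Projecting the $n$-th perverse cohomology onto its summand with full support gives a map $P\to\bH^q(X,\IO_X^p)$. The subspace and the map are canonical, and hence $\bC^*$-equivariant. The class $a'(\alpha)$ lies in $P$. It maps to $\alpha$, because an endomorphism of $\IC_X$ is determined generically. Its component of weight $w$ then also maps to $\alpha$, so $\beta\neq0$.

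\smallskip\noindent\emph{Step 3: restriction to $V^S$.}
Suppose that $p+q=n$, and let $e=\dim V^S$. Points of $V^S$ have closed $G$-orbits \cite{Luna}, so $V^S$ meets the null cone only at the origin. Hence $i\colon V^S\to X$ is finite. It is not surjective, since no point of $V^S$ is stable. We have
$$h_{S*}\bQ_{Y_S}\cong\bigoplus_k i_*\bQ_{V^S}\otimes H^k(W^\circ/S)[-k].$$
The $k$-th summand lies in perverse degree $k+e$. If $k+e>n$, there is no nonzero morphism from $\IC_X[-n]$ to this summand for degree reasons. If $k+e=n$, there is none because $\IC_X$ has no nonzero quotient supported on a proper closed subset.

It remains to consider $k+e<n$. In this range $H^k(W^\circ/S)=H^k(BS)$, which vanishes for odd $k$ and is a sum of copies of $\bQ(-l)$ for $k=2l$. The contribution of this summand to $H^{p,q}$ is a sum of copies of $H^{q-l}(V^S,\Omega^{p-l})$. As $V^S$ is affine, this vanishes unless $l=q$. In that case $p-l=n-2q=n-k>e$, so it vanishes as well.

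Thus $a(\alpha)$ maps to zero in $H^{p,q}(h_{S*}\bQ_{Y_S})$, and we conclude by \eqref{diagram}.
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Theorem~\ref{estimate}]
Suppose that $\bH^q(X,\IO^p_X)$ has a nonzero class of weight $w$, and let $\beta$ be as in Lemma~\ref{lift}. As $X$ is affine, $p+q\leq n$. The class $\beta$ is represented by an element of
$$\big(\bC[V]\otimes\wedge^{p-q}V^\vee\otimes\Sym^q\mathfrak g^\vee\big)^G.$$
Hence $w\geq p-q\geq0$ and
$$\delta=\big(w-(p-q)\big)+(n-p-q)\geq0.$$

Assume that $\delta=0$. Then $p+q=n$ and $w=p-q$. So $\beta$ has constant coefficients, that is, it is an equivariant polynomial map $\beta\colon\mathfrak g\to\wedge^wV^\vee$. The cocycle condition says that the contraction of $\beta(x)$ with $x\cdot v$ vanishes for all $x\in\mathfrak g$ and $v\in V$.

For general $x\in\mathfrak s$ we have $V=V^S\oplus x\cdot V$. Thus $\beta(x)$ is determined by its restriction to $V^S$. This restriction vanishes by Lemma~\ref{lift}, since
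$$H_S^{p,q}(V^S)=\Gamma(V^S,\Omega^{p-q})\otimes\Sym^q\mathfrak s^\vee.$$
So $\beta$ vanishes on $\mathfrak s$. As $G\cdot\mathfrak s$ is dense in $\mathfrak g$, we get $\beta=0$, a contradiction. This proves the first assertion.

By \eqref{duality} and graded local duality, the part of weight $w$ of $\bH^q_{\{0\}}(X,\IO^p_X)$ is dual to the part of weight $-w$ of $\bH^{n-q}(X,\IO_X^{n-p})$. The substitution $(p,w)\mapsto(n-p,-w)$ changes the sign of $\delta$. The second assertion follows.
\end{proof}

\section{The Dolbeault Theorem}\label{S5}

We return to a general stack $\xX$ as in \S\ref{S2.1}, with a closed embedding $X\subset A$ into a smooth variety.

\begin{thm}\label{main}\emph{(Dolbeault theorem)}
\begin{enumerate}
\item The maps $R\rho_*\bB^\bullet\to R\rho_*\aA^\bullet_-\to R\rho_*\aA_+^\bullet$ are isomorphisms.
\item There is a unique isomorphism $R\rho_*\bB^\bullet\cong\IO_X^\bullet$ in $\mathsf D(A)$ that commutes with the maps to $J=R\rho_*\Omega_{\tX}^\bullet(\log D)$.
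\end{enumerate}
In particular, there are canonical isomorphisms
$$R\rho_*\big(\wedge^\bullet E\otimes L_\pm\big)\cong\IO^\bullet_X$$
in $\mathsf D(A)$. They are equivariant for any linear algebraic group acting on $\xX$ and $A$.
\end{thm}

\begin{proof}
Put $K=R\rho_*\bB^\bullet$. Since $\Phi(J)$ has no cohomology in negative degrees, statement (2) is equivalent to the following:
\begin{itemize}
\item[($*$)] $\Phi(K)$ is a sheaf in degree zero, and the map $\Phi(K)\to\hH^0\Phi(J)$ is injective with image $\gr^F\IC_X$.
\end{itemize}
In this form, uniqueness and equivariance are automatic. We prove (1) and ($*$) by induction on the maximal dimension of a stabilizer. If it is zero, then $D=\emptyset$, $E=\Omega_{\xX}$ and $K=J=\IO^\bullet_X$.

\smallskip\noindent\emph{Step 1: reduction to cone models.}
Both statements are \'etale local on $A$. If $X\subset A'$ is another embedding, then \'etale locally there is a morphism $u\colon A\to A'$ that is the identity on $X$. The direct image $Ru_*$ carries the diagram $K\to J\leftarrow\IO_X^\bullet$ for $A$ to the diagram for $A'$. So the statements do not depend on $A$ and are \'etale local on $X$. We may thus assume that $\xX=[V/H]$.

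Suppose that they hold for $\xX'=[V/H^\circ]$. Embed its good moduli space $X'$ in a smooth variety with a morphism $u$ to $A$ extending the finite map $X'\to X$. Then $\Phi(Ru_*K')$ is a sheaf, which maps isomorphically onto
$$\gr^Fu_*\IC_{X'}\subset\hH^0\Phi(Ru_*J').$$
Now take invariants under $H/H^\circ$. By Lemma~\ref{bundle}(2), the invariant parts of $Ru_*K'$ and $Ru_*J'$ are $K$ and $J$. The invariant part of $u_*\IC_{X'}$ is $\IC_X$. This gives ($*$) for $\xX$, and (1) descends in the same way.

Finally, a product with a smooth variety $V_0$ replaces every object involved by its external product with $\Omega^\bullet_{V_0}$. So we may assume that $\xX=[V/G]$ is a cone model.

\smallskip\noindent\emph{Step 2: truncations.}
Embed $X$ in an affine space $A$ by homogeneous invariants $y_k$ of degrees $d_k$. Since $V^G=0$, we have $d_k\geq2$. Global sections identify the equivariant version of $\mathsf D(A)$ with a derived category of modules over
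$$\Lambda=\bC[y_k]\otimes\wedge^\bullet[dy_k],$$
bigraded by $(p,w)$. Multiplication by $y_k$ raises both $w$ and $\delta$ by $d_k$. Multiplication by $dy_k$ raises $w$ by $d_k$ and $\delta$ by $d_k-2\geq0$. Hence every bigraded module $N$ has submodules
$$N_+\subset N_{\geq0}\subset N,$$
where $N_{\geq 0}$ is the part with $w\geq0$, and $N_+$ is the part with $w\geq0$ and $\delta>0$. Both are exact functors of $N$.

Let $A^*=A-\{0\}$. We claim that for $N=K$ and for $N=\IO_X^\bullet$ the maps
\begin{equation}\label{trunc1}
R\Gamma(A,N)\longleftarrow R\Gamma(A,N)_+\lr R\Gamma(A^*,N)_+
\end{equation}
are isomorphisms, and so are
\begin{equation}\label{trunc2}
R\Gamma(A,J)\longleftarrow R\Gamma(A,J)_{\geq0}\lr R\Gamma(A^*,J)_{\geq0}.
\end{equation}
For $K$ and $J$, push forward to $\tP$ along the affine morphisms from $\tX$ and $\tX-D_1$, and apply Lemma~\ref{extend}. For $\IO_X^\bullet$, the two assertions of Theorem~\ref{estimate} give the two isomorphisms in \eqref{trunc1}.

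\smallskip\noindent\emph{Step 3: extension across the vertex.}
By \eqref{trunc1} and \eqref{trunc2}, for $N=K$ and for $N=\IO_X^\bullet$, the morphism $N\to J$ is recovered from its restriction to $A^*$ as
$$R\Gamma(A^*,N)_+\lr R\Gamma(A^*,J)_{\geq0}.$$
Over $A^*$, all stabilizers have dimension less than $\dim G$. By induction there is a $\bC^*$-equivariant isomorphism $K|_{A^*}\cong\IO^\bullet_X|_{A^*}$ over $J|_{A^*}$. It therefore induces an isomorphism $K\cong\IO_X^\bullet$ over $J$. This proves ($*$).

By induction again,
$$R\Gamma(\tX-D_1,\aA^\bullet_\pm)=R\Gamma(\tX-D_1,\bB^\bullet)=R\Gamma(A^*,\IO_X^\bullet).$$
By Theorem~\ref{estimate}, every nonzero bigraded component of the cohomology of this complex has either $\delta<0$, or both $w\geq0$ and $\delta>0$. So the last three conditions of Lemma~\ref{extend} select the same components. This proves (1).
\end{proof}

\begin{cor}\label{dolb}
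If $X$ is projective, then for all $p$ and $q$
$$IH^{p,q}(X)\cong H^q\big(\tX,\wedge^pE\otimes L_\pm\big).$$
\end{cor}

\begin{proof}
By strictness of projective direct images \cite[5.3.1]{Sai88}, we have $\bH^q(X,\IO^p_X)=\gr_F^pIH^{p+q}(X,\bC)$.
\end{proof}

\begin{rmk}
Let $\bC^*$ act on $\bC^4$ with weights $(1,1,-1,-1)$, so that $X$ is the conifold. Then $\widetilde X$ is the blowup of the vertex, with exceptional divisor $Z=\bP^1\times\bP^1$. The direct images of $\aA^0_\pm,\dots,\aA^3_\pm$ on $\widetilde X$ are
$$\oO(Z),\quad\Omega^1(\log Z),\quad\Omega^2(\log Z)(-Z),\quad\Omega^3(-Z).$$
The theorem says that their derived pushforwards to $X$ agree with those of the ordinary differential forms on either small resolution.
\end{rmk}

\section{Virtual Structure Sheaves and Vanishing Cycles}\label{S6}

In this section we use Theorem~\ref{main} to compute the virtual structure sheaf of \cite{KS1} for a critical locus.

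Let $f$ be a regular function on $X$, and let $\mM\subset\xX$ be the critical locus of $f\circ\pi$. Its good moduli space is a closed subscheme $M\subset X$. Let $T$ be a torus, possibly trivial, which acts on $\xX$ so that $f$ transforms by a character $\kappa$. After passing to a cover of $T$, we fix a square root $\kappa^{1/2}$. As $X$ is normal and quasi-projective, we may choose the embedding $X\subset A$ to be equivariant. Using the graph of $f$, we may also assume that $f$ extends to a function on $A$ with character $\kappa$.

\subsection{The symmetrized virtual structure sheaf}
Let $\tM\subset\tX$ be the intrinsic stabilizer reduction of the d-critical stack $\mM$ \cite{KLS, Sav}. It maps to $M$ under $\rho$.

\begin{prop}\label{kls}
The stack $\tM$ is the zero locus of $df\in\Gamma(\tX,E\otimes\kappa^{-1})$. Its almost perfect obstruction theory from \cite{KS1} is induced by the perfect obstruction theory of this zero locus.
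\end{prop}

\begin{proof}
We recall the construction (\cite[\S1.2, \S2.3, \S\S5--6]{KLS}, \cite[\S5]{KS1}), taking slices of $(\xX,f)$ as d-critical charts. One starts with the bundle $F=\Omega$ and the section $df$. At a blowup $b$ with exceptional divisor $Z$, one replaces $F$ by the kernel of $b^*F\to b^*F^{mv}|_Z$, where $F^{mv}$ is the moving part of $F$ along the center. At the end, one passes to the subbundle $F^{\mathrm{red}}$ of forms that vanish on the orbits.

This gives a vector bundle on each of a family of \'etale charts of $\tX$, equal to $\Omega_{\tX}$ away from $D$. On such a chart, $\tM$ and its obstruction theory are those of the zero locus of $df\in\Gamma(F^{\mathrm{red}})$. The changes of slice act by pullback of forms. So it suffices to show that $F^{\mathrm{red}}=E$ as subsheaves of $\Omega_{\tX}(*D)$.

Both are locally free, so we may check this at the generic point of $D_i$. There only one blowup is nontrivial. In the notation of Lemma~\ref{bundle}(1), it produces $F=\Omega_{V_0}\boxplus b^*\Omega_N(-Z)$. For the blowup of the origin in a vector space, $b^*\Omega_N=\Omega(\log Z)(-Z)$. The forms in $F$ that vanish on the orbits are therefore given by \eqref{generic}.
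\end{proof}

The virtual canonical bundle of $\tM$ is thus the restriction of $K^{\mathrm{vir}}=K_{\tX}\otimes\det E\otimes\kappa^{-n}$. Put
$$\Theta_\pm=\det E\otimes L_\pm\otimes\kappa^{-n/2}.$$
By Lemma~\ref{bundle}(3), we have $\Theta_\pm^{2}=K^{\mathrm{vir}}(\pm D)$. So $\Theta_\pm$ are the two roundings of the square root of $K^{\mathrm{vir}}$ along $D$.

They can also be described in terms of the standard orientation $K_{\xX}\otimes\kappa^{-n/2}$ of $\mM$. Let $r_i$ be the dimension of the stabilizer along the center that produces $D_i$. That center has codimension $c_i+r_i$, so $\Theta_+$ is the pullback of the orientation twisted by $\sum r_iD_i$.

\begin{defi}\emph{(Symmetrized virtual structure sheaf)}
Fix either sign. We define $\Ovir_{\tM}$ to be the Koszul complex of the section $df$ of $E\otimes\kappa^{-1}$, tensored with $\Theta_\pm$.
\end{defi}

This is a complex on $\tX$ whose cohomology sheaves live on $\tM$. By Proposition~\ref{kls}, its class in $K_0^T(\tM)$ is $[\oO^{\mathrm{vir}}_{\tM}]\otimes\Theta_\pm$. When $\xX=\xX^s$, it is the sheaf of \cite{NO}.

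For $N\in\mathsf D(A)$, put
$$\Kos_f(N)=\operatorname{Tot}\Big(\bigoplus_pN^p[n-p]\otimes\kappa^{n/2-p},\ df\wedge\Big).$$
Up to the twist by characters, this is the derived restriction of $\Phi(N)$ to the graph of $df$ in $T^*A$.

\begin{thm}\label{kos}
For either choice of sign, there is a canonical $T$-equivariant isomorphism
$$R\rho_*\Ovir_{\tM}\cong\Kos_f(\IO_X^\bullet).$$
\end{thm}

\begin{proof}
We have $\wedge^kE^\vee\otimes\det E=\wedge^{n-k}E$, and contraction with $df$ becomes wedge product with $df$. Hence $R\rho_*\Ovir_{\tM}=\Kos_f(R\rho_*\aA_\pm^\bullet)$. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{Comparison with vanishing cycles}
Let $\sM$ be the filtered $\mathcal D_A$-module underlying $\IC_X$. Its direct image under the graph embedding $A\to A\times\bC_t$ is
$$\sM_f=\bigoplus_{k\geq0}\sM\,\partial_t^k,\qquad F_j\sM_f=\bigoplus_{k\geq0}F_{j-k}\sM\,\partial_t^k.$$
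Let $V_\bullet$ be its increasing $V$-filtration, indexed discretely by $\bQ$ so that $t\partial_t-\alpha$ is nilpotent on $\varphi_\alpha:=\gr^V_\alpha\sM_f$. By \cite[3.2.1]{Sai88}, the filtration $F$ on each $\varphi_\alpha$ is good over $\mathcal D_A$, and there are isomorphisms
\begin{align}
t&\colon F_jV_\alpha\sM_f\xrightarrow{\ \sim\ }F_jV_{\alpha-1}\sM_f&&(\alpha<0),\label{V1}\\
\partial_t&\colon F_j\varphi_\alpha\xrightarrow{\ \sim\ }F_{j+1}\varphi_{\alpha+1}&&(\alpha>-1).\label{V2}
\end{align}

The vanishing cycle module $\varphi_f\IC_X$ is the sum of the $\varphi_\alpha$ with $-1<\alpha\leq0$. It is supported on $M$. Indeed, at a closed point outside $\mM$, the invariant covector $df$ is nonzero on the fixed part $V^H$ of the slice. So $f$ is \'etale locally a projection from a product.

For proper $M$, we put
$$H^i(M,\varphi_f\IC_X)_\lambda=\gr^F_j\bH^i(A,\DR\varphi_\alpha),\qquad\lambda=\alpha-j,\quad-1<\alpha\leq0.$$
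This is the grading by Hodge level and monodromy that defines the Hodge spectrum. For $f=0$, the piece of degree $\lambda=p$ is $IH^{p,n+i-p}(X)$. For $f=x^k$ on the line, the degrees are $1/k,\dots,(k-1)/k$.

\begin{thm}\label{bps}\emph{(Comparison with refined BPS invariants)}
Suppose that $\kappa$ is nontrivial.
\begin{enumerate}
\item In $K_0^T(M)$ we have
$$\rho_*[\Ovir_{\tM}]=\sum_{-1<\alpha\leq0}\ \sum_j\kappa^{n/2+j}\,[\gr_j^F\DR\varphi_\alpha].$$
\item If $M$ is proper, then for every $i$ there is an isomorphism of representations of $T$
$$\bH^i\big(\tX,\Ovir_{\tM}\big)\cong\bigoplus_{\lambda\in\bQ}H^i(M,\varphi_f\IC_X)_\lambda\otimes\kappa^{n/2-\lambda}.$$
Here $T$ acts only on the second factors, and $\kappa^{n/2-\lambda}$ is a character of $T$ whenever the first factor is nonzero.
\end{enumerate}
\end{thm}

\begin{proof}
The critical values of $f$ form a finite set stable under scaling. So $M$ is set-theoretically contained in $f^{-1}(0)$.

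Let $\DR_A$ denote the de Rham complex in the directions of $A$, and put $C_l=\gr_l^F\DR_A(\sM_f)$. A vector field $\theta$ on $A$ acts on $\gr^F\sM_f=(\gr^F\sM)[\partial_t]$ by $\theta-\theta(f)\partial_t$. Therefore
$$C_l=\bigoplus_{j\leq l}\gr^F_j\DR(\sM)\,\partial_t^{\,l-j},$$
with differential deformed by $df$. The operator $\partial_t$ has character $\kappa^{-1}$. So $C_l\otimes\kappa^{n/2+l}$ is the subcomplex of $\Kos_f(\IO_X^\bullet)$ formed by the terms with $p\geq-l$. The other terms are acyclic for $l\gg0$. By Theorem~\ref{kos},
\begin{equation}\label{Cl}
R\rho_*\Ovir_{\tM}\cong C_l\otimes\kappa^{n/2+l}\qquad(l\gg0).
\end{equation}

The complex $C_l$ consists of coherent $\oO_A$-modules, on which $t$ acts as $f$. It has a $T$-invariant filtration by the subcomplexes $V_\alpha C_l=\gr_l^F\DR_A(V_\alpha\sM_f)$, with graded pieces $\gr_l^F\DR\varphi_\alpha$. By coherence, $V_\alpha C_l=C_l$ for large $\alpha$.

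We claim that $V_{-1}C_l$ is acyclic for $l\gg0$. By \eqref{V1}, multiplication by $f$ is injective on $V_{-1}C_l$, with cokernel $V_{-1}C_l/V_{-2}C_l$. This cokernel is an extension of finitely many complexes $\gr^F_l\DR\varphi_\alpha$ with $-2<\alpha\leq-1$. These are acyclic for $l\gg0$ because $F$ is good. So $f$ acts bijectively on the coherent cohomology sheaves of $V_{-1}C_l$. By Nakayama's lemma, they vanish near $f^{-1}(0)$. Away from $f^{-1}(0)$ we have $V_{-1}C_l=C_l$, which is acyclic there by \eqref{Cl}. This proves the claim.

By \eqref{V2}, for $-1<\alpha\leq0$ and $k\geq0$ we have
$$\gr^F_l\DR\varphi_{\alpha+k}\cong\gr^F_{l-k}\DR\varphi_\alpha\otimes\kappa^{-k}.$$
Hence $R\rho_*\Ovir_{\tM}$ is represented by a complex with a finite invariant filtration whose graded pieces are, up to acyclic ones,
\begin{equation}\label{pieces}
\gr^F_j\DR\varphi_\alpha\otimes\kappa^{n/2+j},\qquad-1<\alpha\leq0,\quad j\in\mathbb Z.
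\end{equation}
This proves (1).

Suppose that $M$ is proper. By strictness \cite[2.14]{Sai90},
$$\bH^i(A,\gr_j^F\DR\varphi_\alpha)=\gr^F_j\bH^i(A,\DR\varphi_\alpha).$$
An element $\tau$ of the Lie algebra of $T$ induces a vector field $\tau_A+d\kappa(\tau)\,t\partial_t$ on $A\times\bC$. It acts on the equivariant $\mathcal D$-module $\sM_f$ as minus right multiplication by this vector field. On $\DR\varphi_\alpha$, the Lie derivative along $\tau_A$ is null-homotopic by Cartan's formula. So $\tau$ acts on $\bH^i(A,\DR\varphi_\alpha)$ as $-d\kappa(\tau)\,t\partial_t$, whose only eigenvalue is $-\alpha\,d\kappa(\tau)$.

It follows that $T$ acts on the hypercohomology of \eqref{pieces} through the single character $\kappa^{n/2+j-\alpha}$. Since $\kappa$ is nontrivial, distinct pairs $(\alpha,j)$ give distinct characters. The spectral sequence of the filtration therefore degenerates, and the filtration splits canonically. This proves (2).
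\end{proof}

\section{Applications}\label{S7}

We now specialize to quivers with potential. Theorem~\ref{kos} allows us to transfer the identities of \cite{MR} for intersection complexes to the invariants of Kirwan blowups.

\subsection{Integrality and wall crossing}
Let $Q$ be a quiver with Euler form $(d,e)$ and with a potential $W$. Let $T$ act by rescaling the arrows, so that $f=\operatorname{Tr}W$ has character $\kappa$. We assume that some one-parameter subgroup of $T$ gives positive weight to every oriented cycle. Then the equivariant Euler characteristics $\chi^T$ below are well defined.

Fix a King stability condition. We assume that it is \emph{generic}, meaning that $(d,e)=(e,d)$ whenever $d$ and $e$ have the same slope. For $d\neq0$, let $\xX_d$ be the stack of semistable representations of dimension $d$, rigidified by the scalars. Let $X_d$ be its good moduli space and $\mM_d\subset\xX_d$ the critical locus of $f$. Define
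$$\DTK_d=\chi^T\big(\Ovir_{\tM_d}\big).$$
If there are no stable representations, then $\tM_d$ is empty and $\DTK_d=0$. Otherwise $\varphi_f\IC_{X_d}$ is, up to a Tate twist, the BPS sheaf of \cite{DM}. So for nontrivial $\kappa$ and proper $M_d$, Theorem~\ref{bps} identifies $\DTK_d$ with the Hodge spectrum of BPS cohomology.

For a framing vector $m$, let $H_{m,d}$ be the critical locus of $f$ in the smooth moduli space of stable framed representations (cf.\ \cite[\S2.2]{MR}). Put $y=-\kappa^{-1/2}$, and introduce variables $x^d$ with
$$x^dx^e=y^{(d,e)-(e,d)}x^{d+e}.$$
Those with $d$ in the monoid $\Lambda_\mu$ of dimension vectors of slope $\mu$ commute. Let $\Exp$ be the plethystic exponential for which these $x^d$ and the characters of $T$, including $\kappa^{1/2}$, are line elements.

\begin{thm}\label{quiver}
\begin{enumerate}
\item \emph{(Integrality)} For every slope $\mu$,
$$\sum_{d\in\Lambda_\mu}y^{m\cdot d}\chi^T\big(\Ovir_{H_{m,d}}\big)x^d=\Exp\Big(\sum_{0\neq d\in\Lambda_\mu}\frac{y^{2m\cdot d}-1}{y-y^{-1}}\,\DTK_d\,x^d\Big).$$
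\item \emph{(Wall crossing)} The product
$$\prod_\mu\Exp\Big(\sum_{0\neq d\in\Lambda_\mu}\frac{\DTK_d}{y-y^{-1}}\,x^d\Big),$$
taken in order of decreasing slope, does not depend on the generic stability condition.
\end{enumerate}
\end{thm}

\begin{proof}
For a $T$-equivariant mixed Hodge module $\sM$ on one of the ambient moduli spaces, put
$$\operatorname{dr}(\sM)=\sum_p\kappa^{-p}\chi^T\big(\gr^F_{-p}\DR\sM\big).$$
As $T$ is connected, an equivariant structure is unique and passes to subquotients. So $\operatorname{dr}(\sM)$ depends only on the class of $\sM$ in the Grothendieck group of mixed Hodge modules. The map $\operatorname{dr}$ commutes with proper direct images, with external products, and with symmetric powers \cite{MSS}. It sends the Lefschetz class $\bL$ to $\kappa^{-1}$. We extend it by $\bL^{1/2}\mapsto y$, in accordance with the convention of \cite{MR} that $-\bL^{1/2}$ is a line element.

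Let $\mathcal{IC}_d=\bL^{-n/2}\IC_{X_d}[-n]$, where $n=\dim X_d$, if stable representations exist. Otherwise let $\mathcal{IC}_d=0$. By Theorem~\ref{kos},
\begin{equation}\label{real}
\operatorname{dr}(\mathcal{IC}_d)=\sum_p(-1)^{n-p}\kappa^{n/2-p}\chi^T(\IO^p_{X_d})=\DTK_d.
\end{equation}
Similarly, let $\mathcal{IC}_{m,d}$ be the direct image on $X_d$ of the normalized constant Hodge module of the smooth framed moduli space. Then $\operatorname{dr}(\mathcal{IC}_{m,d})=\chi^T(\Ovir_{H_{m,d}})$.

Let $\mathsf a_d$ be $\bL^{(d,d)/2}$ times the class over $X_d$ of the unrigidified semistable stack. Theorem 1.1 and the framed correspondence of \cite[\S4]{MR} state that
\begin{align*}
\sum_{d\in\Lambda_\mu}\mathsf a_d&=\Sym\Big(\sum_{d\neq0}\frac{\mathcal{IC}_d}{\bL^{1/2}-\bL^{-1/2}}\Big),\\
\sum_{d\in\Lambda_\mu}\bL^{m\cdot d/2}\,\mathcal{IC}_{m,d}&=\Sym\Big(\sum_{d\neq0}\frac{\bL^{m\cdot d}-1}{\bL^{1/2}-\bL^{-1/2}}\,\mathcal{IC}_d\Big),
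\end{align*}
where $\Sym$ refers to the direct sum of representations. Applying $\operatorname{dr}$ to the second identity gives (1).

Push the first identity forward along the projective morphisms to the moduli spaces of semisimple representations. By the Harder-Narasimhan stratification \cite{Rei}, the ordered product of the series $\sum_{d\in\Lambda_\mu}\mathsf a_dx^d$ is the corresponding series for the stack of all representations. That series does not depend on the stability condition. Applying $\operatorname{dr}$ and \eqref{real} gives (2).
\end{proof}

Unlike the simple $\bC^*$-wall crossings of \cite[\S7.1]{KS2}, part (2) allows arbitrary stabilizers, both on the wall and on either side of it.

\subsection{Zero-dimensional sheaves on $\bC^3$}
Take the quiver with one vertex and three loops, with $W=x_1[x_2,x_3]$. Then $\mM_d$ is the rigidified stack of sheaves of length $d$ on $\bC^3$. It has no stable points when $d>1$. Let $t_1,t_2,t_3$ be the characters of the coordinates, so that $\kappa=t_1t_2t_3$, and write $[s]=s^{1/2}-s^{-1/2}$.

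\begin{cor}\label{c3}
For every $d\geq1$,
$$\DTK_d=\frac{[t_1t_2][t_1t_3][t_2t_3]}{[t_1][t_2][t_3]}.$$
\end{cor}

\begin{proof}
For $d=1$ we have $\tM_1=\bC^3$ and $f=0$. Hence
$$\DTK_1=-\kappa^{3/2}\prod_i\frac{1-t_i/\kappa}{1-t_i},$$
which is the stated function. For $m=1$, the space $H_{1,d}$ is the Hilbert scheme of $d$ points on $\bC^3$. With $x=\kappa^{1/2}z$, Theorem~\ref{quiver}(1) reads
$$\sum_{d\geq0}(-z)^d\chi^T\big(\Ovir_{H_{1,d}}\big)=\Exp\Big(-\sum_{d\geq1}\frac{[\kappa^d]}{[\kappa]}\,\DTK_d\,z^d\Big).$$
Nekrasov's formula, proved by Okounkov \cite[\S3]{Oko}, says that the left hand side equals
$$\Exp\Big(\frac{-z\,\DTK_1}{(1-\kappa^{1/2}z)(1-\kappa^{-1/2}z)}\Big)=\Exp\Big(-\sum_{d\geq1}\frac{[\kappa^d]}{[\kappa]}\,\DTK_1\,z^d\Big).$$
Comparing the two expressions gives $\DTK_d=\DTK_1$.
\end{proof}

\begin{thebibliography}{BDIKP25}

\bibitem[AHR20]{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

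\bibitem[BGG78]{BGG} I. N. Bernstein, I. M. Gelfand and S. I. Gelfand, \emph{Algebraic bundles over $\bP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).

\bibitem[BDIKP25]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[DM20]{DM} B. Davison and S. Meinhardt, \emph{Cohomological Donaldson-Thomas theory of a quiver with potential, and quantum enveloping algebras}, Invent. Math. 221 (2020).

\bibitem[ER21]{ER} D. Edidin and D. Rydh, \emph{Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021).

\bibitem[HRS22]{HRS} J. Hekking, D. Rydh and M. Savvas, \emph{Stabilizer reduction for derived stacks and applications to sheaf-theoretic invariants}, arXiv:2209.15039.

\bibitem[JT17]{JT} Y. Jiang and R. P. Thomas, \emph{Virtual signed Euler characteristics}, J. Algebraic Geom. 26 (2017).

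\bibitem[JS12]{JS} D. Joyce and Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).

\bibitem[KeS21]{KeS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Kie04]{Kiem} Y.-H. Kiem, \emph{Intersection cohomology of quotients of nonsingular varieties}, Invent. Math. 155 (2004).

\bibitem[KLS17]{KLS} Y.-H. Kiem, J. Li and M. Savvas, \emph{Generalized Donaldson-Thomas invariants via Kirwan blowups}, arXiv:1712.02544.

\bibitem[KS19]{KS1} Y.-H. Kiem and M. Savvas, \emph{K-theoretic generalized Donaldson-Thomas invariants}, arXiv:1912.04966.

\bibitem[KS20]{KS2} Y.-H. Kiem and M. Savvas, \emph{Localizing virtual structure sheaves for almost perfect obstruction theories}, Forum Math. Sigma 8 (2020).

\bibitem[Kin24]{Kin} T. Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.

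\bibitem[KM24]{KM} T. Kinjo and N. Masuda, \emph{Global critical chart for local Calabi-Yau threefolds}, Int. Math. Res. Not. (2024).

\bibitem[Kir85]{Kir85} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).

\bibitem[Kir86]{Kir86} F. Kirwan, \emph{Rational intersection cohomology of quotient varieties}, Invent. Math. 86 (1986).

\bibitem[Lau83]{Lau} G. Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es}, Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[Lun75]{Luna} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem[MSS11]{MSS} L. Maxim, M. Saito and J. Sch\"urmann, \emph{Symmetric products of mixed Hodge modules}, J. Math. Pures Appl. 96 (2011).

\bibitem[MR19]{MR} S. Meinhardt and M. Reineke, \emph{Donaldson-Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).

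\bibitem[MiR10]{MiR} I. Mirkovi\'c and S. Riche, \emph{Linear Koszul duality}, Compos. Math. 146 (2010).

\bibitem[NO16]{NO} N. Nekrasov and A. Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. 3 (2016).

\bibitem[Oko15]{Oko} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem[PS01]{PS} W. Pardon and M. Stern, \emph{Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities}, J. Reine Angew. Math. 533 (2001).

\bibitem[Rei03]{Rei} M. Reineke, \emph{The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. 152 (2003).

\bibitem[Sab99]{Sab} C. Sabbah, \emph{On a twisted de Rham complex}, Tohoku Math. J. 51 (1999).

\bibitem[Sai88]{Sai88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

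\bibitem[Sai00]{Sai00} M. Saito, \emph{Mixed Hodge complexes on algebraic varieties}, Math. Ann. 316 (2000).

\bibitem[Sav20]{Sav} M. Savvas, \emph{Intrinsic stabilizer reduction and generalized Donaldson-Thomas invariants}, arXiv:2005.13768.

\bibitem[Tel00]{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem[Tho20]{Tho} R. P. Thomas, \emph{Equivariant K-theory and refined Vafa-Witten invariants}, Comm. Math. Phys. 378 (2020).

\bibitem[Web99]{Web} A. Weber, \emph{A morphism of intersection homology induced by an algebraic map}, Proc. Amer. Math. Soc. 127 (1999).

\end{thebibliography}

\end{document}
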